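\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ind}{\operatorname{ind}}
\newcommand{\grlf}{\operatorname{Gr_{l.f.}}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\be}{\mathbf e}
\newcommand{\bg}{\mathbf g}
\newcommand{\he}{\hat{\mathbf e}}

\title[Caldero--Chapoton type formulas via reflections of polynomials]{Caldero--Chapoton type formulas via reflections of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To a skew-symmetrizable matrix and an integer vector we attach an explicit rational vector field on each space of tuples of monic polynomials. We prove that the generating series of the indices of these vector fields satisfies the Derksen--Weyman--Zelevinsky recursion at every vertex. It follows that in every skew-symmetrizable cluster algebra, with respect to every initial seed, each coefficient of the $F$-polynomial of a cluster monomial is such an index. No acyclicity, unfolding or potential is needed. For injective modules over the algebras of Gei\ss--Leclerc--Schr\"oer, the zero scheme of the vector field is the spectrum of the cohomology ring of the locally free quiver Grassmannian.
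\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The formula of Caldero and Chapoton \cite{CC} identifies the coefficients of a cluster variable of Dynkin type with Euler characteristics of quiver Grassmannians. Derksen, Weyman and Zelevinsky \cite{DWZ} extended it to all skew-symmetric exchange matrices. Their proof rests on a recursion: when a representation is mutated at a vertex, the generating function of these Euler characteristics changes in the same way as an $F$-polynomial.

Less is known for skew-symmetrizable matrices. Gei\ss, Leclerc and Schr\"oer \cite{GLS1,GLS5} introduced locally free quiver Grassmannians and obtained the formula in Dynkin types. Mou \cite{Mou} proved the recursion for these varieties at sinks and sources, which settles rank 2. He singled out as open the problem of extending the recursion, and with it Caldero--Chapoton type formulas, to all skew-symmetrizable matrices.

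The representation-theoretic approaches to that problem require extra structure, such as an unfolding \cite{Dem} or a suitable system of bimodules \cite{LZ,Fei}. Mutation creates arrows in opposite directions, and arrows which cancel numerically need not cancel in the chosen structure. For each of the two kinds of structure there are matrices that do not admit it; see \cite[Example 14.4]{LZ} and \cite{Fei}.

In this paper we avoid this difficulty by discarding the modules. We keep only what would be the Chern polynomials of the tautological bundles on the quiver Grassmannian. Arrows then become exponents, and opposite arrows always cancel. The Euler characteristic is replaced by the index of an explicit vector field, and the reflection of a module is replaced by the passage from a polynomial to a complementary factor. Our main results are the following.
\begin{enumerate}
\item For any skew-symmetrizable matrix, the generating series of these indices satisfies the Derksen--Weyman--Zelevinsky recursion at \emph{every} vertex.
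\item The $F$-polynomial of any cluster monomial, with respect to any seed, is such a generating series. Each coefficient is thus given by a closed formula in the exchange matrix and the $\bg$-vector.
\item In the presence of a reddening sequence and full rank, the same formula gives a basis of the upper cluster algebra.
\end{enumerate}
This answers the problem above in full generality, but in a modified form. We do not construct modules whose Grassmannians have these Euler characteristics, and we prove nothing about quantum cluster algebras.

\subsection{The formula}\label{sub:formula}
Let $B=(b_{ij})$ be an $n\times n$ integer matrix with $c_ib_{ij}=-c_jb_{ji}$ for some positive integers $c_1,\dots,c_n$, and let $\bg=(g_i)\in\mathbb Z^n$. We write $[a]_+=\max(a,0)$.

For $d\in\mathbb N$, let $\cP_d$ be the affine space of monic polynomials of degree $d$ in $\mathbb C[w]$, and let $\cV_d$ be the vector space of polynomials of degree less than $d$. If $Q\in\cP_d$ and a rational function $R$ has no pole at the roots of $Q$, then $R$ has a remainder $R\bmod Q\in\cV_d$. For $\be=(e_i)\in\mathbb N^n$ put $\cP_\be=\prod_i\cP_{e_i}$ and $\cV_\be=\prod_i\cV_{e_i}$. For $Q=(Q_1,\dots,Q_n)\in\cP_\be$ define
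\begin{equation}\label{eq:tau}
R_k\coloneqq w^{-g_k}\prod_{j=1}^nQ_j^{-b_{kj}},\qquad
\tau(Q)\coloneqq\big(R_k\bmod Q_k\big)_{k=1}^n\in\cV_\be .
\end{equation}
Since $\cV_\be$ is the tangent space of $\cP_\be$, we may regard $\tau$ as a rational vector field.

Let $N_\be(B,\bg)$ be the \emph{index} of $\tau$ at the point $o=(w^{e_1},\dots,w^{e_n})$. It is the number of solutions of $\tau(Q)=t$ in a fixed small neighbourhood of $o$, for a general $t\in\cV_\be$ sufficiently close to $0$. Corollary~\ref{cor:zeros} shows that this number is well defined. Set
\[
F_{B,\bg}(y_1,\dots,y_n)\coloneqq\sum_{\be\in\mathbb N^n}N_\be(B,\bg)\,y^\be .
\]

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:intro-main}
Let $B$ be any skew-symmetrizable matrix. The $F$-polynomial of a cluster monomial with $\bg$-vector $\bg$, with respect to an initial seed with exchange matrix $B$, is $F_{B,\bg}$.
\end{theorem}

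In particular, $F$-polynomials have non-negative coefficients and constant term $1$. These two facts are known from \cite{GHKK}, and earlier from \cite{DWZ,LS} in the skew-symmetric case. Our proof does not use them.

\begin{example}
Let $n=1$ and $\bg=(-p)$ with $p\geq0$. Then $\tau(Q)=w^p\bmod Q$. The coefficients of this remainder are the defining relations of the cohomology ring of the Grassmannian $\operatorname{Gr}(e,p)$, with $Q$ in the role of the Chern polynomial of the tautological bundle. The index is $\binom pe$.
\end{example}

\begin{example}
Let $B=\begin{psmallmatrix}0&-2\\3&0\end{psmallmatrix}$. The cluster variable $x_5$ computed in the introduction of \cite{Mou} has $\bg=(1,-3)$ and $F$-polynomial
\[
1+3y_2(1+y_1)+3y_2^2(1+y_1)^3+y_2^3(1+y_1)^5 .
\]
For $\be=(1,1)$ write $Q_1=w-u$ and $Q_2=w-v$. The equation $\tau(Q)=t$ reads
\[
\frac{(u-v)^2}{u}=t_1,\qquad\frac{v^3}{(v-u)^3}=t_2 .
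\]
Its solutions are $(u,v)=\big((\lambda-1)^2t_1,\ \lambda(\lambda-1)t_1\big)$ with $\lambda^3=t_2$. All three tend to the origin with $t$, so $N_{(1,1)}=3$.
\end{example}

\begin{example}
Let $B$ be the oriented triangle with $b_{12}=b_{23}=b_{31}=-1$, and let $\bg=(-1,0,0)$ and $\be=(1,1,1)$. With $Q_i=w-u_i$ we have
\[
\tau_2=\frac{u_2-u_3}{u_2-u_1},\qquad\tau_3=\frac{u_3-u_1}{u_3-u_2}.
\]
Thus $\tau_2(1-\tau_3)=1$, and $N_\be=0$. In \cite{DWZ} this vanishing comes from the relations of a potential. Here no potential has to be chosen.
\end{example}

\subsection{The key recursion}
For $k\in\{1,\dots,n\}$, let $B'=\mu_k(B)$, so that $b'_{ij}=-b_{ij}$ if $k\in\{i,j\}$ and
\[
b'_{ij}=b_{ij}+[b_{ik}]_+[b_{kj}]_+-[-b_{ik}]_+[-b_{kj}]_+
\]
otherwise. Define $\bg'$ by
\begin{equation}\label{eq:gmut}
g'_k=-g_k,\qquad g'_i=g_i+[b_{ik}]_+[g_k]_+-[-b_{ik}]_+[-g_k]_+\quad(i\neq k).
\end{equation}
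The operation $(B,\bg)\mapsto(B',\bg')$ is an involution. Finally, put
\begin{equation}\label{eq:ymut}
y'_k=y_k^{-1},\qquad y'_j=y_j\,y_k^{[b_{kj}]_+}(1+y_k)^{-b_{kj}}\quad(j\neq k).
\end{equation}

\begin{theorem}[Theorem~\ref{thm:recursion}]
For all $B$, $\bg$ and $k$,
\[
(1+y_k)^{-[-g_k]_+}F_{B,\bg}(y)=(1+y'_k)^{-[g_k]_+}F_{B',\bg'}(y').
\]
\end{theorem}

When $k$ is a sink and $g_k\le0$, this has the form of the key recursion in \cite[Section 4]{Mou}. No condition is placed on $\bg$, so the series $F_{B,\bg}$ are compatible with mutation even when they do not come from cluster monomials. This leads to the basis in Theorem~\ref{thm:basis}.

\subsection{Other related work}
The most general Caldero--Chapoton formula for skew-symmetrizable matrices known to us is due to Fei \cite{Fei}. It uses traces of monodromy on Grassmannians over $\mathbb C((t))$, and applies to matrices with a good modulation, a class that includes all acyclic matrices. Rupel \cite{Rup} obtained a quantum formula for acyclic valued quivers.

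The broken line formula of Gross, Hacking, Keel and Kontsevich \cite{GHKK} holds for all skew-symmetrizable matrices. It takes as input a scattering diagram, which is constructed recursively. Arg\"uz and Bousseau \cite{AB} relate these diagrams to logarithmic Gromov--Witten invariants. Keel and Yu \cite{KY} construct theta functions by naive counts of non-archimedean curves in smooth affine log Calabi--Yau varieties containing a torus, and compare them with those of \cite{GHKK} for skew-symmetric seeds under further hypotheses. Theirs is the closest earlier work in spirit, since a solution of $\tau(Q)=t$ can be viewed as a parametrized disc in a cluster variety. Our count requires no geometric hypothesis, and our argument uses neither scattering diagrams nor moduli of curves.

The equations $\tau(Q)=t$ are of a familiar kind. For skew-symmetric $B$ and constant $t_k$, they are the vacuum, or Bethe, equations of a two-dimensional quiver gauge theory \cite{NS}. Benini, Park and Zhao \cite{BPZ} observed that Seiberg duality replaces $Q_k$ by a complementary factor, and that the polynomials obey cluster exchange relations. This operation is analogous to the reproduction procedure of Mukhin and Varchenko \cite{MV}. Bethe equations with non-symmetric exponents occur in \cite{FHR}. We borrow the operation from this literature. What we add is the local index, for which the operation yields an exact recursion. The overall plan of the proof, in which binomial coefficients are split off from a part common to both sides, follows \cite{CZ,DWZ,Mou}.

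\subsection{Organization}
Section~\ref{sec:index} collects standard facts on indices. In Section~\ref{sec:fields} we locate the zeros of $\tau$. The recursion is proved in Section~\ref{sec:reflections} and applied to cluster monomials in Section~\ref{sec:monomials}. Section~\ref{sec:acyclic} compares $\tau$ with locally free quiver Grassmannians, and Section~\ref{sec:beyond} treats arbitrary $\bg$-vectors.

\section{Indices of meromorphic maps}\label{sec:index}

Let $Y$ be a complex manifold and $V$ a complex vector space, both of dimension $N$. Let $\phi\colon Y\dashrightarrow V$ be a meromorphic map. Its \emph{graph} $\Gamma_\phi\subset Y\times V$ is the closure of its ordinary graph over any dense open set on which $\phi$ is holomorphic. It is an analytic set of pure dimension $N$, and we give it the reduced structure. We call $y\in Y$ a \emph{zero} of $\phi$ if $(y,0)\in\Gamma_\phi$. A zero may be a point of indeterminacy.

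If $y$ is an isolated zero, the projection $\Gamma_\phi\to V$ restricts to a finite branched covering from a neighbourhood of $(y,0)$ onto a neighbourhood of $0$. The \emph{index} $\ind_y\phi$ is its number of sheets. By Samuel's formula, it is also the multiplicity of the ideal generated by the linear coordinates of $V$ in the local ring of $\Gamma_\phi$ at $(y,0)$. We call this ideal the \emph{ideal of $\phi$}. If $y$ is not a zero, we put $\ind_y\phi=0$. If $N=0$, the index is $1$. See \cite[\S\S3, 10]{Chi} and \cite[\S4.3]{Ful} for these standard facts.

\begin{lemma}\label{lem:index}
Suppose that $y$ is an isolated zero of $\phi$ or is not a zero.
\begin{enumerate}
\item There are arbitrarily small neighbourhoods $\mathcal N$ of $y$ such that, for every $t\in V$ sufficiently close to $0$, the map $\phi-t$ has finitely many zeros in $\mathcal N$ and their indices add up to $\ind_y\phi$.
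\item If an isomorphism of germs $(\Gamma_\phi,(y,0))\cong(\Gamma_\psi,(z,0))$ takes the ideal of $\phi$ to the ideal of $\psi$, then $\ind_y\phi=\ind_z\psi$. In particular, the index is unchanged when $\phi$ is multiplied by an invertible matrix of holomorphic functions on $Y$.
\item For any vector space $V'$, we have $\ind_{(y,0)}(\phi\times\mathrm{id}_{V'})=\ind_y\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (3) follow from the description by sheets, and part (2) from the description as a multiplicity. In (2) both germs are allowed to be empty.
\end{proof}

\section{The vector fields}\label{sec:fields}

Fix $B$, $\bg$ and $\be$. Let $\cP_\be^\circ\subset\cP_\be$ be the dense open set on which $wQ_1\cdots Q_n$ has only simple roots. The map $\tau=(\tau_k)$ of \eqref{eq:tau} is regular on $\cP_\be^\circ$, where $\tau_k$ is the polynomial interpolating $R_k$ at the roots of $Q_k$. Write
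\[
R_k=\frac{P_k^-}{P_k^+},\qquad P_k^\pm\coloneqq w^{[\pm g_k]_+}\prod_jQ_j^{[\pm b_{kj}]_+}.
\]
The polynomials $P_k^+$ and $P_k^-$ do not involve $Q_k$, and they are coprime on $\cP_\be^\circ$. Divisibility by a monic polynomial is a closed condition, so
\begin{equation}\label{eq:divides}
Q_k\ \text{divides}\ P_k^--t_kP_k^+\qquad\text{for all }(Q,t)\in\Gamma_\tau .
\end{equation}

The next lemma is a form of Weil reciprocity. It is the only place where the symmetrizer is used.

\begin{lemma}\label{lem:weil}
Let $(Q,t)\in\Gamma_\tau$, and let $z$ be a root of $Q_k$. If $z\neq0$, or if $\bg\in\mathbb N^n$, then $t_k(z)\neq0$.
\end{lemma}

\begin{proof}
Choose a sequence $Q^{(l)}\in\cP_\be^\circ$ with $Q^{(l)}\to Q$ and $t^{(l)}\coloneqq\tau(Q^{(l)})\to t$. Let $n_i$ be the multiplicity of $z$ as a root of $Q_i$. For large $l$, let $Z_i$ be the set of the $n_i$ roots of $Q_i^{(l)}$ close to $z$. Then
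\[
\prod_i\prod_{u\in Z_i}\big|t_i^{(l)}(u)\big|^{c_i}
=\prod_i\prod_{u\in Z_i}\Big(|u|^{-c_ig_i}\prod_{j\neq i}\ \prod_{Q_j^{(l)}(v)=0}|u-v|^{-c_ib_{ij}}\Big).
\]
For $u\in Z_i$ and $v\in Z_j$, the total exponent of $|u-v|$ on the right is $-c_ib_{ij}-c_jb_{ji}=0$. Each of the other factors $|u-v|$ has a finite nonzero limit. Under either hypothesis, the factors $|u|^{-c_ig_i}$ are bounded away from $0$. Hence the right side is bounded away from $0$. The left side tends to $\prod_i|t_i(z)|^{c_in_i}$, and $n_k>0$. Therefore $t_k(z)\ne0$.
\end{proof}

\begin{corollary}\label{cor:zeros}
If $(Q,t)\in\Gamma_\tau$ and $t_j=0$, then $Q_j=w^{e_j}$. In particular, $o$ is the only possible zero of $\tau$. If $\bg\in\mathbb N^n$ and $\be\neq0$, then $\tau$ has no zero.
\end{corollary}

\begin{definition}
We put $N_\be(B,\bg)\coloneqq\ind_o\tau$ and $F_{B,\bg}\coloneqq\sum_\be N_\be(B,\bg)y^\be$.
\end{definition}

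A general fibre of the branched covering lies over $\cP_\be^\circ$, so this agrees with the description in Section~\ref{sub:formula}. The series $F_{B,\bg}$ has non-negative integer coefficients and constant term $1$. By Corollary~\ref{cor:zeros},
\begin{equation}\label{eq:initial}
F_{B,\bg}=1\qquad\text{if }\bg\in\mathbb N^n .
\end{equation}

\begin{remark}\label{rmk:algebra}
The definition is purely algebraic. Let $A_\be\subset\mathbb C(\cP_\be)$ be the algebra generated by the coefficients of the $Q_k$ and the $\tau_k$. It is the coordinate ring of $\Gamma_\tau$. Let $J_\be\subset A_\be$ be the ideal generated by the $\sum_ie_i$ coefficients of the $\tau_k$. Then $A_\be/J_\be$ is zero or a finite-dimensional local algebra, and $N_\be(B,\bg)$ is the multiplicity of $J_\be$. Since $J_\be$ is either the unit ideal or a parameter ideal,
\[
N_\be(B,\bg)\le\dim A_\be/J_\be .
\]
\end{remark}

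\section{Reflections}\label{sec:reflections}

Fix a vertex $k$, and let $(B',\bg')$ be the mutation of $(B,\bg)$ at $k$. Fix also $\he=(e_j)_{j\neq k}$. We write $(\he,d)$ for the vector obtained by inserting $d$ in position $k$, and $\hat Q=(Q_j)_{j\neq k}$. The polynomials $P^\pm\coloneqq P_k^\pm$ depend only on $\hat Q$. Put
\[
p^\pm\coloneqq\deg P^\pm=[\pm g_k]_++\sum_{j\neq k}[\pm b_{kj}]_+e_j,\qquad
m\coloneqq p^+-p^-,\qquad r\coloneqq\min(p^+,p^-).
\]
Replacing $(B,\bg)$ by $(B',\bg')$ interchanges $P^+$ and $P^-$. It therefore preserves $r$ and changes the sign of $m$.

\begin{proposition}\label{prop:slices}
There are $\nu_0,\dots,\nu_r\in\mathbb N$ such that
\begin{align}
\sum_{d\geq0}N_{(\he,d)}(B,\bg)\,y^d&=(1+y)^{[-m]_+}\sum_{a=0}^r\nu_ay^a,\label{eq:slice}\\
\sum_{d\geq0}N_{(\he,d)}(B',\bg')\,y^d&=(1+y)^{[m]_+}\sum_{a=0}^r\nu_ay^{r-a}.\label{eq:slice'}
\end{align}
\end{proposition}

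\begin{proof}
For $d\in\mathbb N$ and $s\in\mathbb C$, consider the rational map
\[
\phi_{d,s}\colon\cP_{(\he,d)}\dashrightarrow\cV_{(\he,d)},\qquad
Q\mapsto\Big((R_j\bmod Q_j)_{j\neq k},\ (R_k-s)\bmod Q_k\Big).
\]
We have $\phi_{d,0}=\tau$, and $\phi_{d,s}-\tau$ is a constant vector depending linearly on $s$. In each space of tuples of monic polynomials, $o$ denotes the tuple of powers of $w$.

\medskip
\textbf{Step I. The numbers $\nu_a$.}
Let $s\notin\{0,1\}$, and write
\[
w^{p^-}-sw^{p^+}=w^rf_s(w).
\]
The polynomial $f_s$ has degree $|m|$, and $f_s(0)\neq0$. If $m\neq0$, its roots are simple and have modulus $|s|^{-1/m}$. By Corollary~\ref{cor:zeros} and \eqref{eq:divides}, every zero of $\phi_{d,s}$ has the form
\begin{equation}\label{eq:zeros}
Q_j=w^{e_j}\ \ (j\neq k),\qquad Q_k=w^aq,
\end{equation}
where $0\le a\le r$ and $q$ is a monic divisor of $f_s$ of degree $d-a$. In particular, the zeros are isolated. For $0\le a\le r$, define
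\[
\nu_a\coloneqq\ind_o\phi_{a,s}.
\]
If $s$ stays close to some $s_0\notin\{0,1\}$, the roots of $f_s$ stay away from $0$. Then $o$ is the only possible zero of $\phi_{a,s}$ in a fixed neighbourhood of $o$. By Lemma~\ref{lem:index}(1), the number $\nu_a$ is a locally constant function of $s$. As $\mathbb C\setminus\{0,1\}$ is connected, it does not depend on $s$.

\medskip
\textbf{Step II. The binomial factor.}
We claim that the index of $\phi_{d,s}$ at the point \eqref{eq:zeros} is $\nu_a$.

Since $w^a$ and $q$ are coprime, the factorization $Q_k=Q_k^0Q_k^1$, with $Q_k^0$ near $w^a$ and $Q_k^1$ near $q$, gives local coordinates $(\hat Q,Q_k^0,Q_k^1)$. We modify $\phi_{d,s}$ by two invertible holomorphic matrices. First, by the Chinese remainder theorem, we may replace $(R_k-s)\bmod Q_k$ by the pair
\[
(R_k-s)\bmod Q_k^0,\qquad\xi\coloneqq(R_k-s)\bmod Q_k^1 .
\]
Second, multiplication by $Q_k^1$ is invertible on $\mathbb C[w]/(Q_j)$ near our point, because $q(0)\neq0$. So we may remove the factor $(Q_k^1)^{-b_{jk}}$ from $R_j$ for every $j\neq k$. After these changes the map becomes
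\[
\big(\phi_{a,s}(\hat Q,Q_k^0),\ \xi(\hat Q,Q_k^1)\big).
\]

The map $\xi$ is holomorphic near our point and vanishes there. Its derivative with respect to $Q_k^1$ is invertible. Indeed, the roots $z_i$ of $Q_k^1$ are local coordinates, and $\xi$ differs from $(R_k(z_i)-s)_i$ by an invertible Vandermonde matrix. At our point $R_k=w^{-m}$, which has nonzero derivative at each root of $q$. Hence $(\hat Q,Q_k^0,\xi)$ are local coordinates, and the claim follows from Lemma~\ref{lem:index}(2) and (3).

Now apply Lemma~\ref{lem:index}(1) to $\tau=\phi_{d,0}$, with $s\neq0$ small. If $m<0$, all the points \eqref{eq:zeros} tend to $o$ as $s\to0$, and there are $\binom{-m}{d-a}$ choices of $q$ for each $a$. If $m\geq0$, only a point with $q=1$ can lie in the given neighbourhood of $o$. In both cases
\[
N_{(\he,d)}(B,\bg)=\sum_{a=0}^r\binom{[-m]_+}{d-a}\nu_a ,
\]
which is \eqref{eq:slice}.

\medskip
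\textbf{Step III. The complementary factor.}
Fix $s\notin\{0,1\}$ and $0\le a\le r$. On the space $Y=\cP_{\he}\times\cP_a\times\cP_{r-a}$ of triples $(\hat Q,Q_k,Q'_k)$, put $W=Q_kQ'_k$ and consider
\[
\psi\colon Y\dashrightarrow\cV_{\he}\times\cV_r,\qquad
(\hat Q,Q_k,Q'_k)\mapsto\Big((R_j\bmod Q_j)_{j\neq k},\ (R_k-s)\bmod W\Big).
\]
Here $R_j$ is still formed with $Q_k$ and does not involve $Q_k'$. We claim that $\ind_o\psi=\nu_a$.

Write points of $\Gamma_\psi$ as $(\hat Q,Q_k,Q'_k;\hat t,\sigma)$, and points of $\Gamma_{\phi_{a,s}}$ as $(\hat Q,Q_k;\hat t,\rho)$. Euclidean division
\begin{equation}\label{eq:division}
\sigma=\rho+zQ_k,\qquad\rho\in\cV_a,\quad z\in\cV_{r-a},
\end{equation}
defines a holomorphic map
\[
\Gamma_\psi\longrightarrow\Gamma_{\phi_{a,s}}\times\cV_{r-a},\qquad
(\hat Q,Q_k,Q'_k;\hat t,\sigma)\mapsto(\hat Q,Q_k;\hat t,\rho;z).
\]

We construct its inverse near $(o,0)$. Take a point of the target near $(o,0)$, and define $\sigma$ by \eqref{eq:division}. The polynomial $P^--(s+\sigma)P^+$ is close to $w^rf_s$, so it has exactly $r$ roots near $0$. Let $W$ be the monic polynomial with these roots. By the Weierstrass preparation theorem it depends holomorphically on $(\hat Q,\sigma)$. By \eqref{eq:divides}, the polynomial $Q_k$ divides $P^--(s+\sigma)P^+$. Its roots are near $0$, so it divides $W$. Set $Q'_k=W/Q_k$.

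On the dense subset where $(\hat Q,Q_k)\in\cP^\circ_{(\he,a)}$, the polynomials $P^+$ and $P^-$ are coprime, and hence so are $W$ and $P^+$. There $\psi$ is holomorphic at $(\hat Q,Q_k,Q'_k)$ with value $(\hat t,\sigma)$. By continuity we have defined a holomorphic map of germs into $\Gamma_\psi$. It is inverse to the previous map, because on $\Gamma_\psi$ the polynomial $Q_kQ_k'$ divides $P^--(s+\sigma)P^+$ and has $r$ roots near $0$.

By \eqref{eq:division}, the coefficients of $\sigma$ generate the same ideal as those of $\rho$ and $z$. The claim follows from Lemma~\ref{lem:index}(2) and (3).

\medskip
\textbf{Step IV. The reflection.}
Let $R'_j$ and $\nu'_b$ be defined in the same way for $(B',\bg')$. Let $\psi'$ be the map of Step III for $(B',\bg')$, the parameter $s^{-1}$ and the degree $r-a$. We regard $\psi'$ as a map on the same space $Y$, with $Q_k'$ as the polynomial at the vertex $k$ and $Q_k$ as its complement. By Steps I and III, $\ind_o\psi'=\nu'_{r-a}$.

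The mutation rules for $B$ and $\bg$ give $R'_k=R_k^{-1}$ and, for $j\neq k$,
\begin{equation}\label{eq:Rmut}
R'_j=\begin{cases}R_j\,(W/P^+)^{b_{jk}}&\text{if }b_{jk}\geq0,\\
R_j\,(W/P^-)^{b_{jk}}&\text{if }b_{jk}\leq0.\end{cases}
\end{equation}
On $\Gamma_\psi$ we have
\begin{equation}\label{eq:exchange}
P^--(s+\sigma)P^+=WU,
\end{equation}
where the coefficients of the polynomial $U$ are regular functions of $(\hat Q,Q_k,Q_k',\sigma)$. At $(o,0)$ we have $U=f_s$. Hence, near $(o,0)$, both $U$ and $s+\sigma$ are invertible modulo $W$ and modulo every $Q_j$.

Consider a point of $\Gamma_\psi$ near $(o,0)$ at which $wQ'_kQ_1\cdots Q_n$ has simple roots. Such points are dense. If $b_{jk}>0$, then $b_{kj}<0$ and $Q_j$ divides $P^-$. In that case \eqref{eq:exchange} gives $W/P^+\equiv-(s+\sigma)/U$ modulo $Q_j$. If $b_{jk}<0$, then $Q_j$ divides $P^+$, and $W/P^-\equiv1/U$ modulo $Q_j$. Together with \eqref{eq:Rmut}, this yields
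\[
R'_j\equiv(-s-\sigma)^{[b_{jk}]_+}\,U^{-b_{jk}}\,R_j\pmod{Q_j}\qquad(j\neq k).
\]
Moreover $R_k\equiv s+\sigma$ modulo $W$, so
\[
R'_k-s^{-1}\equiv-\frac{\sigma}{s(s+\sigma)}\pmod W .
\]
Thus the value of $\psi'$ is obtained from the value of $\psi$ by an invertible matrix, which is holomorphic on a neighbourhood of $(o,0)$ in $Y\times\cV_{\he}\times\cV_r$. This defines a holomorphic map of germs $\Gamma_\psi\to\Gamma_{\psi'}$ over $Y$, under which the ideal of $\psi'$ pulls back to the ideal of $\psi$.

Interchanging $(B,\bg)$ and $(B',\bg')$ gives such a map in the opposite direction. Both maps commute with the projections to $Y$, which are injective over a dense open set, so they are mutually inverse. In particular, one germ is empty if and only if the other is. By Lemma~\ref{lem:index}(2), we obtain $\nu'_{r-a}=\nu_a$. Now \eqref{eq:slice'} is \eqref{eq:slice} applied to $(B',\bg')$.
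\end{proof}

Denote the left sides of \eqref{eq:slice} and \eqref{eq:slice'} by $F^{\he}(y)$ and $F'^{\,\he}(y)$. They are polynomials, so the following statement makes sense as an identity of power series in the $y_j$, $j\neq k$, over $\mathbb Q(y_k)$.

\begin{theorem}\label{thm:recursion}
With $y'$ as in \eqref{eq:ymut}, we have
\[
(1+y_k)^{-[-g_k]_+}F_{B,\bg}(y)=(1+y'_k)^{-[g_k]_+}F_{B',\bg'}(y').
\]
Moreover, $F_{B,\bg}$ is a polynomial if and only if $F_{B',\bg'}$ is.
\end{theorem}

\begin{proof}
Since $[m]_++r=p^+$, Proposition~\ref{prop:slices} gives
\[
F'^{\,\he}(y_k^{-1})=(1+y_k)^m\,y_k^{-p^+}F^{\he}(y_k).
\]
Substituting $m=g_k+\sum_jb_{kj}e_j$ and $p^+=[g_k]_++\sum_j[b_{kj}]_+e_j$, we obtain
\begin{equation}\label{eq:slicewise}
F'^{\,\he}(y'_k)\prod_{j\neq k}(y'_j)^{e_j}
=(1+y_k)^{g_k}\,y_k^{-[g_k]_+}\,F^{\he}(y_k)\prod_{j\neq k}y_j^{e_j}.
\end{equation}
Summing over $\he$ gives the identity, because $1+y'_k=(1+y_k)/y_k$. The last assertion holds because $F^{\he}$ and $F'^{\,\he}$ are nonzero for the same $\he$.
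\end{proof}

\section{Cluster monomials}\label{sec:monomials}

Let $\widetilde B$ be an $\ell\times n$ integer matrix whose first $n$ rows form $B$. It defines a cluster algebra of geometric type with initial extended cluster $x=(x_1,\dots,x_\ell)$. Put $\hat y_j=\prod_{i=1}^\ell x_i^{b_{ij}}$. Let $\tilde\bg\in\mathbb Z^\ell$ have first $n$ entries $\bg$. Whenever $F_{B,\bg}$ is a polynomial, set
\[
X_{\widetilde B,\tilde\bg}(x)\coloneqq x^{\tilde\bg}\,F_{B,\bg}(\hat y_1,\dots,\hat y_n).
\]
Let $(\widetilde B',x')$ be the mutation of the seed at $k$, and define $\tilde\bg'$ by \eqref{eq:gmut} for all $i\le\ell$.

\begin{proposition}\label{prop:X}
If $F_{B,\bg}$ is a polynomial, then $X_{\widetilde B,\tilde\bg}(x)=X_{\widetilde B',\tilde\bg'}(x')$.
\end{proposition}

\begin{proof}
The elements $\hat y_j$ mutate by \eqref{eq:ymut}; see \cite[Proposition 3.9]{FZ}. So Theorem~\ref{thm:recursion} gives
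\[
F_{B',\bg'}(\hat y')=(1+\hat y_k)^{g_k}\,\hat y_k^{-[g_k]_+}F_{B,\bg}(\hat y).
\]
The exchange relation is $x'_k=x_k^{-1}(1+\hat y_k)\prod_ix_i^{[-b_{ik}]_+}$. Hence
\[
(x')^{\tilde\bg'}(1+\hat y_k)^{g_k}\,\hat y_k^{-[g_k]_+}
=x_k^{g_k}\prod_{i\neq k}x_i^{\,g'_i-g_k[-b_{ik}]_+-[g_k]_+b_{ik}}.
\]
By \eqref{eq:gmut}, the exponent of $x_i$ equals $g_i$ for either sign of $g_k$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $B$ be skew-symmetrizable, and let $u$ be a cluster monomial with $\bg$-vector $\bg$ with respect to $B$. Then the $F$-polynomial of $u$ is $F_{B,\bg}$. In other words, its coefficient of $y^\be$ is the index at $o$ of the vector field \eqref{eq:tau}.
\end{theorem}

\begin{proof}
Take principal coefficients $x_{n+1}=y_1,\dots,x_{2n}=y_n$ at the initial seed. In a seed containing $u$, we can write $u$ as a monomial with non-negative exponents. By \eqref{eq:initial}, this monomial is one of the functions $X$ attached to that seed. Now mutate back to the initial seed. By Theorem~\ref{thm:recursion} and Proposition~\ref{prop:X}, there are $\mathbf h,\mathbf f\in\mathbb Z^n$ such that $F_{B,\mathbf h}$ is a polynomial and
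\[
u=x_1^{h_1}\cdots x_n^{h_n}\,y^{\mathbf f}\,F_{B,\mathbf h}(\hat y).
\]
Setting $x_1=\dots=x_n=1$ shows that the $F$-polynomial of $u$ is $y^{\mathbf f}F_{B,\mathbf h}(y)$. An $F$-polynomial is a polynomial which is not divisible by any $y_j$, by \cite[Propositions 3.6 and 5.2]{FZ}. Since $F_{B,\mathbf h}$ has constant term $1$, we get $\mathbf f=0$. The $\hat y_j$ have degree zero in the grading that defines $\bg$-vectors \cite[Section 6]{FZ}, so $\mathbf h=\bg$.
\end{proof}

\section{The acyclic case}\label{sec:acyclic}

This section makes precise, in a basic case, the sense in which the $Q_k$ are Chern polynomials. We use the notation of \cite{GLS1,Mou}. Let $H=H_{\mathbb C}(C,D,\Omega)$, with $\Omega$ acyclic, and let $B=B(C,\Omega)$. There are arrows $k\to j$, for $j\neq k$, exactly when $b_{kj}<0$. In that case the bimodule ${}_kH_j$ is free of rank $-b_{kj}$ over $H_k=\mathbb C[\varepsilon_k]/(\varepsilon_k^{c_k})$. For a locally free $H$-module $M$, the variety $\grlf(\be,M)$ parametrizes the locally free submodules of rank vector $\be$. Let $I_k$ be the indecomposable injective module at $k$.

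\begin{proposition}
Let $M=\bigoplus_kI_k^{a_k}$ and $\bg=(-a_1,\dots,-a_n)$. With $A_\be$ and $J_\be$ as in Remark~\ref{rmk:algebra},
\[
A_\be/J_\be\cong H^*\big(\grlf(\be,M),\mathbb C\big),
\]
and both sides have dimension $N_\be(B,\bg)=\chi(\grlf(\be,M))$.
\end{proposition}

\begin{proof}
Put $p_k=\deg P_k^-=a_k+\sum_j[-b_{kj}]_+e_j$. The algebra $H$ is the tensor algebra of its arrow bimodules over $\prod_iH_i$. Decomposing paths by their first arrow and dualizing shows that
\[
M_{k,\mathrm{out}}\colon M_k\longrightarrow\bigoplus_{k\to j}{}_kH_j\otimes M_j
\]
is surjective with kernel $H_k^{a_k}$.

We choose the components $U_k$ of a locally free submodule one at a time, starting from the sinks. The only condition on $U_k$ is that it be a free submodule of rank $e_k$ of the preimage $L_k$ of $\bigoplus_{k\to j}{}_kH_j\otimes U_j$. The module $L_k$ is free of rank $p_k$. The choices of $U_k$ form a bundle with contractible fibres over the Grassmann bundle of $e_k$-planes in $L_k/\varepsilon_kL_k$.

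Let $\mathcal U_j$ be the vector bundle with fibres $U_j/\varepsilon_jU_j$. The bundle with fibres $L_k/\varepsilon_kL_k$ is filtered by a trivial bundle of rank $a_k$ and $[-b_{kj}]_+$ copies of $\mathcal U_j$ for each $j$. Identify $Q_j$ with the monic polynomial whose roots are the Chern roots of $\mathcal U_j$. The corresponding polynomial for $L_k/\varepsilon_kL_k$ is then $P_k^-$. The usual presentation of the cohomology of a Grassmann bundle gives
\[
H^*\big(\grlf(\be,M),\mathbb C\big)\cong
\mathbb C[\cP_\be]\big/\big(\text{coefficients of }P_k^-\bmod Q_k,\ 1\le k\le n\big).
\]
This ring is concentrated in even degrees and has dimension $\prod_k\binom{p_k}{e_k}$. By \eqref{eq:divides}, it surjects onto $A_\be/J_\be$. By Remark~\ref{rmk:algebra}, it now suffices to show that $N_\be(B,\bg)=\prod_k\binom{p_k}{e_k}$.

Let $k$ be a source. Then $P_k^+=1$, so $r=0$ in Proposition~\ref{prop:slices}, and \eqref{eq:slice} gives
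\[
N_\be(B,\bg)=\binom{p_k}{e_k}N_{(\he,0)}(B,\bg).
\]
The last factor is the index for the matrix with the vertex $k$ deleted. Deleting a source does not change the other $p_j$, and we conclude by induction on $n$.
\end{proof}

\section{Beyond cluster monomials}\label{sec:beyond}

A \emph{reddening sequence} for $B$ is a sequence of mutations after which all $\mathbf c$-vectors are non-positive. Seeds admitting one are called injective-reachable in \cite{Qin}. We use the following criterion of Qin \cite[Theorem 4.3.1]{Qin}.

Suppose that $\widetilde B$ has rank $n$ and that $B$ has a reddening sequence. Let $(S_{\tilde\bg})_{\tilde\bg\in\mathbb Z^\ell}$ be elements of the upper cluster algebra, with frozen variables inverted. Assume that in every seed $S_{\tilde\bg}$ is a Laurent monomial times a polynomial in the $\hat y_j$ with constant term $1$. Assume also that the exponent of this monomial is $\tilde\bg$ in the initial seed and transforms by \eqref{eq:gmut}. Then the $S_{\tilde\bg}$ form a basis.

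\begin{theorem}\label{thm:basis}
If $B$ has a reddening sequence, then $F_{B,\bg}$ is a polynomial for every $\bg\in\mathbb Z^n$. If moreover $\widetilde B$ has rank $n$, then the $X_{\widetilde B,\tilde\bg}$, $\tilde\bg\in\mathbb Z^\ell$, form a basis of the upper cluster algebra. This basis contains all cluster monomials, and its elements have non-negative coefficients in every seed.
\end{theorem}

\begin{proof}
For $\theta\in\mathbb R^n$, let
\[
h_{B,\bg}(\theta)=\sup\{\theta\cdot\be\mid N_\be(B,\bg)\neq0\}\in[0,\infty].
\]
Substitute $y_i=T^{\theta_i}$ in \eqref{eq:slicewise}, and compare orders of growth as $T\to+\infty$. All coefficients are non-negative, so no cancellation occurs. Taking the supremum over $\he$ gives
\[
h_{B',\bg'}(\theta')=h_{B,\bg}(\theta)+g_k[\theta_k]_+-[g_k]_+\theta_k ,
\]
where $\theta'_k=-\theta_k$ and $\theta'_j=\theta_j+[b_{kj}]_+\theta_k-b_{kj}[\theta_k]_+$ for $j\neq k$. Thus finiteness of $h$ is preserved by mutation.

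Start with $\theta=(-1,\dots,-1)$, for which $h_{B,\bg}(\theta)=0$. By Theorem~\ref{thm:main} and \cite[Proposition 5.6]{FZ}, the $\mathbf c$-vectors are sign-coherent. Comparing recursions, we see that after any sequence of mutations $-\theta_j$ is the sum of the entries of the $j$-th $\mathbf c$-vector. At the end of a reddening sequence, all $\theta_j$ are therefore positive. Finiteness of $h$ then says that the series attached to the final seed is a polynomial. By Theorem~\ref{thm:recursion}, so is $F_{B,\bg}$.

By Proposition~\ref{prop:X}, each $X_{\widetilde B,\tilde\bg}$ is a Laurent polynomial with non-negative coefficients in every seed, and it has the form required by Qin's criterion. The cluster monomials belong to this family by \eqref{eq:initial}.
\end{proof}

\begin{remark}
In view of \cite{KY}, we expect $X_{\widetilde B,\tilde\bg}$ to be the theta function of \cite{GHKK} for every $\tilde\bg$. We have proved this only for cluster monomials.
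\end{remark}

\begin{thebibliography}{GHKK18}

\bibitem[AB23]{AB}
H.~Arg\"uz and P.~Bousseau, \emph{Fock--Goncharov dual cluster varieties and Gross--Siebert mirrors}, J. Reine Angew. Math. \textbf{802} (2023), 125--171.

\bibitem[BPZ15]{BPZ}
F.~Benini, D.~S. Park, and P.~Zhao, \emph{Cluster algebras from dualities of 2d $\mathcal N=(2,2)$ quiver gauge theories}, Comm. Math. Phys. \textbf{340} (2015), 47--104.

\bibitem[CC06]{CC}
P.~Caldero and F.~Chapoton, \emph{Cluster algebras as Hall algebras of quiver representations}, Comment. Math. Helv. \textbf{81} (2006), 595--616.

\bibitem[CZ06]{CZ}
P.~Caldero and A.~Zelevinsky, \emph{Laurent expansions in cluster algebras via quiver representations}, Mosc. Math. J. \textbf{6} (2006), 411--429.

\bibitem[Chi89]{Chi}
E.~M. Chirka, \emph{Complex analytic sets}, Kluwer, Dordrecht, 1989.

\bibitem[Dem11]{Dem}
L.~Demonet, \emph{Categorification of skew-symmetrizable cluster algebras}, Algebr. Represent. Theory \textbf{14} (2011), 1087--1162.

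\bibitem[DWZ10]{DWZ}
H.~Derksen, J.~Weyman, and A.~Zelevinsky, \emph{Quivers with potentials and their representations II: applications to cluster algebras}, J. Amer. Math. Soc. \textbf{23} (2010), 749--790.

\bibitem[Fei26]{Fei}
J.~Fei, \emph{Ramified quivers with potentials, monodromy characters, and cluster bases I}, arXiv:2610.09868.

\bibitem[FZ07]{FZ}
S.~Fomin and A.~Zelevinsky, \emph{Cluster algebras IV: Coefficients}, Compos. Math. \textbf{143} (2007), 112--164.

\bibitem[FHR22]{FHR}
E.~Frenkel, D.~Hernandez, and N.~Reshetikhin, \emph{Folded quantum integrable models and deformed $\mathcal W$-algebras}, Lett. Math. Phys. \textbf{112} (2022), no.~80.

\bibitem[Ful98]{Ful}
W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, Berlin, 1998.

\bibitem[GLS17]{GLS1}
C.~Gei\ss, B.~Leclerc, and J.~Schr\"oer, \emph{Quivers with relations for symmetrizable Cartan matrices I: Foundations}, Invent. Math. \textbf{209} (2017), 61--158.

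\bibitem[GLS18]{GLS5}
C.~Gei\ss, B.~Leclerc, and J.~Schr\"oer, \emph{Quivers with relations for symmetrizable Cartan matrices V: Caldero--Chapoton formulas}, Proc. Lond. Math. Soc. (3) \textbf{117} (2018), 125--148.

\bibitem[GHKK18]{GHKK}
M.~Gross, P.~Hacking, S.~Keel, and M.~Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018), 497--608.

\bibitem[KY23]{KY}
S.~Keel and T.~Y. Yu, \emph{The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus}, Ann. of Math. (2) \textbf{198} (2023), 419--536.

\bibitem[LFZ16]{LZ}
D.~Labardini-Fragoso and A.~Zelevinsky, \emph{Strongly primitive species with potentials I: mutations}, Bol. Soc. Mat. Mex. (3) \textbf{22} (2016), 47--115.

\bibitem[LS15]{LS}
K.~Lee and R.~Schiffler, \emph{Positivity for cluster algebras}, Ann. of Math. (2) \textbf{182} (2015), 73--125.

\bibitem[Mou22]{Mou}
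L.~Mou, \emph{Locally free Caldero--Chapoton functions via reflections}, arXiv:2206.02289.

\bibitem[MV04]{MV}
E.~Mukhin and A.~Varchenko, \emph{Critical points of master functions and flag varieties}, Commun. Contemp. Math. \textbf{6} (2004), 111--163.

\bibitem[NS09]{NS}
N.~Nekrasov and S.~Shatashvili, \emph{Supersymmetric vacua and Bethe ansatz}, Nuclear Phys. B Proc. Suppl. \textbf{192--193} (2009), 91--112.

\bibitem[Qin24]{Qin}
F.~Qin, \emph{Bases for upper cluster algebras and tropical points}, J. Eur. Math. Soc. \textbf{26} (2024), 1255--1312.

\bibitem[Rup15]{Rup}
D.~Rupel, \emph{Quantum cluster characters for valued quivers}, Trans. Amer. Math. Soc. \textbf{367} (2015), 7061--7102.

\end{thebibliography}

\end{document}
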